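\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mL}{\mathcal{L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Branch points and embedded minimal surfaces]{Branch points and limits of embedded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sequence of embedded minimal surfaces of bounded area in a closed three-manifold subconverges to a stationary varifold. The limit is smooth if the genus or the Morse index stays bounded, and otherwise little is known about its singularities. We show that it can have branch points. In the first part we construct minimal disks in a triangular prism by maximizing the energy of a harmonic map over conformal structures. In the second part we reflect these disks and obtain closed embedded minimal surfaces in a fixed flat three-torus which converge to a minimal surface with two true branch points. Locally, every order of vanishing $m/2$, $m\geqslant 3$, occurs at a singular point whose tangent cone is a plane of multiplicity two. As an application, we find limits of classical solutions of the one-phase Bernoulli problem with degenerate free boundary points of each of these orders.
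\end{abstract}

\maketitle

\section{Introduction}
Compactness theorems are among the basic tools in the theory of minimal surfaces. This paper is concerned with sequences of smooth embedded minimal surfaces in a three-manifold for which only the area is bounded. By the theorem of Allard~\cite{All}, such a sequence subconverges to a stationary integral varifold. If the genus or the Morse index is bounded as well, then the limit is a smooth embedded surface, possibly with multiplicity, see~\cite{CS, Whi87, SS, Sha}. Without these bounds the limit can be singular, and the problem of describing the possible limits was raised by Ketover~\cite{Ket}. Embeddedness is compatible with double curves, which are resolved by Scherk towers~\cite{Law, Tra96, Kap97}, and with more general junctions of an even number of sheets~\cite{Ket}. On the other hand, White~\cite{Whi09} showed that triple junctions never appear. The singularities that cause the most difficulty in regularity theory, see e.g.~\cite{BKMW}, are of the following kind.

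\begin{definition}
\label{def:branch}
A singular point $p$ of a stationary integral $2$-varifold $V$ is a {\em branch point} if:
\begin{itemize}
\item some tangent cone of $V$ at $p$ is a plane with multiplicity at least two;
\item there is no neighbourhood of $p$ in which $V$ is a sum of smooth embedded minimal surfaces.
\end{itemize}
\end{definition}

Minimal surfaces with branch points are plentiful: they are given by the Weierstrass representation, and by the constructions of two-valued graphs in~\cite{SW, FMM}. This leaves the question of whether a branch point can be created in a limit of {\em embedded} minimal surfaces. The gluing methods surveyed in~\cite{Kap11} need the sheets to cross at a positive angle, whereas along a double curve which runs into a branch point the angle tends to zero. We know of no earlier example or obstruction. Our main result answers the question affirmatively, even for closed surfaces.

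\begin{theorem}
\label{torus:thm}
There exist a flat three-torus $\TT$ and closed connected embedded minimal surfaces $\Sigma_n\subset\TT$ of uniformly bounded area which converge as varifolds to the image of a branched minimal immersion $F\colon\Sigma\to\TT$ of a closed connected surface. The map $F$ is injective outside a set of measure zero and fails to be an immersion at exactly two points. Their images are branch points in the sense of Definition~\ref{def:branch}.
\end{theorem}

This is deduced from the case $m=3$ of a local construction. We identify $\RR^3$ with $\CC\times\RR$, with coordinates $(w,x_3)$, and write $\DD_\rho=\{|w|<\rho\}$.

\begin{theorem}
\label{local:thm}
For every integer $m\geqslant 3$ there exist $\rho,t,b>0$ and properly embedded minimal surfaces $M_n\subset \DD_\rho\times(-t,t)$ of uniformly bounded area which converge as varifolds to the two-valued graph
\begin{equation}
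\label{e:graph}
x_3=\pm b\,\Im\big(\tau(w)^{m/2}\big),
\end{equation}
taken with multiplicity one. Here $\tau$ is a real analytic diffeomorphism onto its image, with $\tau(w)=w/a+O(|w|^2)$ for some $a>0$. If $m$ is odd, then the origin is a branch point. If $m$ is even, then the limit consists of two distinct minimal graphs which are tangent at the origin.
\end{theorem}

Taking products with $\RR^k$ gives the same phenomenon for hypersurfaces in every higher dimension. All our examples have multiplicity two at the singular point, and we do not address branch points of higher multiplicity.

In the first part of the paper we construct minimal disks with free boundary in a triangular prism. Along one edge of the prism the boundary alternates many times between the two adjacent faces. For a given conformal structure we minimize the Dirichlet energy, which is a linear problem, and then we {\em maximize} over the conformal structures. A rapidly alternating boundary condition is almost as restrictive as the requirement that the boundary lie on the edge itself. For this reason the maximizers converge strongly to a disk bounded by the edge. No information about the sizes or positions of the individual handles is needed, and so the degenerating angle causes no difficulty.

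In the second part we extend the disks by reflection and prove the two theorems. We also give an application to the one-phase Bernoulli problem. A {\em classical solution} of this problem is a continuous function $u\geqslant0$ such that $\{u>0\}$ is an open set with smooth boundary, $u$ is smooth up to that boundary, and
$$
\Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }\partial\{u>0\}.
$$
Kriventsov and Weiss~\cite{KW} proved a structure theorem for a class of variational solutions which contains the limits of uniformly Lipschitz classical solutions. The delicate points in their work are the {\em degenerate} free boundary points, at which $u$ vanishes faster than linearly. They observe that the functions $|\Re w^{m/2}|$ are variational solutions with such a point, and that the wedges $\theta|\Im w|$, $0<\theta<1$, are limits of classical solutions. We show that degenerate points occur for limits of classical solutions too.

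\begin{theorem}
\label{bernoulli:thm}
For every integer $m\geqslant3$ there exist classical solutions $u_n$ in $\DD_1$ with $|\nabla u_n|\leqslant1$ which converge uniformly to $|\Im\varphi^{m/2}|$, where $\varphi$ is an injective holomorphic function with $\varphi(0)=0$.
\end{theorem}

Several of the ideas we use come from earlier work. Obtaining conformality from variations of the domain goes back to Douglas and Courant~\cite{Cou}. Maximization over conformal structures is used for eigenvalues by Fraser and Schoen~\cite{FS} and, together with reflection groups, by Karpukhin, Kusner, McGrath and Stern~\cite{KKMS}. Minimal disks in polyhedra and their conjugates were studied by Smyth~\cite{Smy} and Karcher~\cite{Kar}; see~\cite{FW} for periodic surfaces built from prisms and~\cite{WW} for boundaries which alternate many times between two planes. Our proof of injectivity is the argument of Krust, see~\cite[Section 3.3]{DHS}, and the passage to the Bernoulli problem is the correspondence of Traizet~\cite{Tra14}.

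\subsection*{Organization of the paper} In~\S\ref{s:prism} we set up the linear problem and describe the geometry of its solutions. In~\S\ref{s:max} we maximize the energy and show that the resulting maps are conformal and converge. In~\S\ref{s:limits} we prove embeddedness and deduce Theorems~\ref{torus:thm},~\ref{local:thm} and~\ref{bernoulli:thm}.

\section{Harmonic maps to a prism}\label{s:prism}

In this section we study harmonic maps from a rectangle whose boundary values lie on the faces of a prism. Fix an integer $m\geqslant 3$ and set $\alpha=\pi/m$, $\beta=\pi/2-\alpha$. Let $T\subset\CC$ be the closed triangle with vertices $0$, $1$ and $c=1+i\tan\alpha$. Its angles are $\alpha$, $\pi/2$, $\beta$, and its sides lie on the lines
$$
\ell_1=\RR,\qquad \ell_2=e^{i\alpha}\RR,\qquad \ell_3=1+i\RR.
$$
For $t>0$ the prism $\Pi=T\times[0,t]$ is bounded by the planes
$$
P_j=\ell_j\times\RR\quad (j=1,2,3),\qquad P_4=\{x_3=0\},\qquad P_5=\{x_3=t\}.
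$$
Let $r_j$ be the reflection in $P_j$, let $d_j$ be the signed distance to $P_j$ which is non-negative on $\Pi$, and let $\nu_j=-\nabla d_j$. Thus $\nu_1=-i$, $\nu_2=ie^{i\alpha}$, $\nu_3=1$, and
\begin{equation}
\label{e:acute}
\nu_i\cdot\nu_j\leqslant0\quad\text{for } i\ne j.
\end{equation}

The domain of our maps is the rectangle $R_s=[0,1]\times[0,s]$ with coordinate $z=x+iy$. We identify its bottom side with $[0,1]$.

\begin{definition}
A {\em pattern} is a finite, possibly empty, union $A\subset[0,1]$ of closed intervals of positive length. It is {\em proper} if $A\ne\varnothing$ and $A\ne[0,1]$. Given $A$, we set $B_1=A$, $B_4=\overline{[0,1]\setminus A}$, and let $B_2$, $B_3$, $B_5$ be the closed left, right and top sides of $R_s$. A {\em corner} is a point which belongs to two of the sets $B_j$. An {\em arc} is a component of the complement of the corners in $\partial R_s$.
\end{definition}

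With boundary values understood as traces, consider the affine spaces
\begin{align*}
\mX(s,A)&=\{X\in H^1(R_s;\RR^3): X(B_j)\subset P_j,\ j=1,\ldots,5\},\\
\widehat\mX(s)&=\mX(s,\varnothing)\cap\mX(s,[0,1]).
\end{align*}
Maps in $\widehat\mX(s)$ send the whole bottom side to the line $P_1\cap P_4$. Therefore, $\widehat\mX(s)\subset\mX(s,A)$ for every pattern $A$. All these spaces contain the map $X_0(z)=(x,ty/s)$. We write $X=(Y,h)$ with $Y$ complex and $h$ real, and denote the energy by
$$
D(X)=\frac12\int_{R_s}|\nabla X|^2=D(Y)+D(h).
$$

If $Z$ is the difference of two maps in $\mX(s,A)$, then $Z\cdot\nu_j=0$ on $B_j$. Since $\nu_2,\nu_3,\nu_5$ is a basis, the Poincar\'e inequality gives $\|Z\|^2_{H^1}\leqslant C D(Z)$, where $C$ is independent of $A$ and locally bounded in $s$. Hence $D$ has a unique minimizer $X_{s,A}$ in $\mX(s,A)$ and a unique minimizer $\widehat X_s$ in $\widehat\mX(s)$. Both are harmonic. Their energies are denoted by $E(s,A)$ and $\widehat E(s)$. The Euler--Lagrange equation for $X_{s,A}$ yields
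\begin{equation}
\label{e:pyth}
\widehat E(s)-E(s,A)=D(\widehat X_s-X_{s,A})\geqslant0.
\end{equation}
The conditions on $Y$ and on $h$ are independent of each other. In particular,
\begin{equation}
\label{e:hat}
\widehat X_s=\Big(\widehat Y_s,\frac{ty}{s}\Big),\qquad \widehat E(s)=e(s)+\frac{t^2}{2s},
\end{equation}
where $\widehat Y_s$ is the horizontal part of $X_{s,[0,1]}$, and $e(s)=D(\widehat Y_s)$ does not depend on $t$.

\begin{proposition}
\label{p:inside}
The image of $X_{s,A}$ is contained in $\Pi$.
\end{proposition}
\begin{proof}
Let $\pi_\Pi$ be the nearest point projection onto $\Pi$. It is the product of the projections onto $T$ and onto $[0,t]$. As $T$ has no obtuse angles, the point of $T$ nearest to a point of $\ell_j\setminus T$ is an endpoint of the side $\ell_j\cap T$. Thus $\pi_\Pi(P_j)\subset P_j$ for all $j$, and $\pi_\Pi\circ X_{s,A}\in\mX(s,A)$. Since $\pi_\Pi$ is $1$-Lipschitz, uniqueness of the minimizer implies $\pi_\Pi\circ X_{s,A}=X_{s,A}$.
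\end{proof}

Let us describe $X=X_{s,A}$ near the boundary. On an arc in $B_j$ the function $d_j\circ X$ vanishes, and the components of $X$ parallel to $P_j$ satisfy the Neumann condition. Hence $X$ extends harmonically across the arc by means of the reflection $r_j$, and its outward normal derivative on the arc has the form
\begin{equation}
\label{e:normal}
\partial_{\mathbf n}X=\lambda\nu_j.
\end{equation}
At a corner $q\in B_i\cap B_j$ the corresponding faces of $\Pi$ meet at an angle $\pi/k$, where $k=m$ if $\{i,j\}=\{1,2\}$ and $k=2$ otherwise. Let $\tau$ be a constant multiple of a power of $z-q$ which maps a neighbourhood of $q$ in $R_s$ onto a sector $0\leqslant\arg\tau\leqslant\pi/k$. The rotation $r_ir_j$ has order $k$, so repeated reflection extends $X$ to a harmonic map of a punctured $\tau$-disk. This map is bounded by Proposition~\ref{p:inside}, and the puncture is removable. In particular, $X$ is continuous on $R_s$. Derivatives at a corner are always taken with respect to $\tau$.

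\begin{proposition}
\label{p:boundary}
Let $A\ne\varnothing$ and $X=X_{s,A}=(Y,h)$.
\begin{itemize}
\item[(a)] The map $Y$ sends the interior of $R_s$ to the interior of $T$, and $\lambda>0$ on the arcs in $B_1\cup B_2\cup B_3$. If $0\in A$, then $dY\ne0$ at the corner $z=0$.
\item[(b)] If $A$ is proper, then $dX\ne0$ everywhere on $\partial R_s$, and $X^{-1}(P_j)=B_j$ for $j=1,\ldots,5$.
\end{itemize}
\end{proposition}
\begin{proof}
We first check that $d_j\circ X\not\equiv0$ for $j\leqslant3$. Suppose that $Y(R_s)\subset\ell_j$, and choose $i\leqslant3$, $i\ne j$, such that $\ell_i$ is not perpendicular to $\ell_j$. On an arc in $B_i$ the map $Y$ is constant. Its normal derivative is both parallel to $\ell_j$ and perpendicular to $\ell_i$, hence zero. Then $Y$ is constant on $R_s$, which is impossible because $\ell_1\cap\ell_2\cap\ell_3=\varnothing$. If $A$ is proper, then $h$ takes both values $0$ and $t$, so that $d_j\circ X\not\equiv0$ for $j=4,5$ as well.

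Let $j$ be an index with $d_j\circ X\not\equiv0$. By the strong maximum principle $d_j\circ X>0$ in the interior, and by the Hopf lemma $\lambda>0$ on the arcs in $B_j$. Let $q\in B_i\cap B_j$ be a corner. The half-space $\{d_j\geqslant0\}$ is the union of $k$ consecutive reflected copies of the wedge $\{d_i,d_j\geqslant0\}$. Therefore, the extension of $d_j\circ X$ is non-negative on a half of the $\tau$-disk and vanishes on its diameter. By the Hopf lemma its differential at $q$ is non-zero. This proves (a) and the first claim in (b).

Now let $A$ be proper. On an arc in $B_j$, for $i\ne j$, formulas~\eqref{e:acute} and~\eqref{e:normal} give
$$
\partial_{\mathbf n}(d_i\circ X)=-\lambda\,\nu_i\cdot\nu_j\geqslant0.
$$
By the Hopf lemma, $d_i\circ X$ has no zeros on this arc. Finally, let $q\in B_i\cap B_j$ be a corner and let $v$ be a direction vector of the edge $\Pi\cap P_i\cap P_j$. The linear function $p\mapsto v\cdot p$ is invariant under $r_i$ and $r_j$. Since the faces of $\Pi$ have no obtuse angles, its values at the two ends of the edge are its extreme values on $\Pi$. If $X(q)$ were an end of the edge, then $v\cdot X$ would have an extremum at the centre of the $\tau$-disk. It would then be constant, although $X$ takes values in the interior of $\Pi$. Hence $X(q)$ lies on no third plane.
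\end{proof}

To study injectivity we use the harmonic map $\widetilde Y\colon R_s\to\CC$ defined by
\begin{equation}
\label{e:conj}
\widetilde Y_z=Y_z,\qquad \widetilde Y_{\bar z}=-Y_{\bar z},\qquad \widetilde Y(0)=0.
\end{equation}
Up to a rotation, it is the harmonic conjugate of $Y$. It is continuous at the corners, because $Y$ is smooth there in the coordinate $\tau$. We also need the Rad\'o--Kneser--Choquet theorem in the following form, see~\cite[Sections 2.2, 3.1, 3.2]{Dur}. Suppose that a continuous map of a closed Jordan domain to $\CC$ is harmonic in the interior, and that its boundary values run once around the boundary of a bounded convex domain, monotonically and in the positive direction, possibly with intervals of constancy. Then it is a diffeomorphism between the interiors, with positive Jacobian.

\begin{proposition}
\label{p:graph}
Let $A\ne\varnothing$. There is $\kappa>0$ such that $\widetilde Y$ maps $R_s$ onto $\kappa T$, the bottom side to $\ell_1$, the left side to $\ell_2$ and the top side to the point $\kappa c$. Two distinct points have the same image only if they lie in the same component of $B_4\cup B_5$. In the interior of $R_s$ one has $|Y_z|>|Y_{\bar z}|$ and
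\begin{equation}
\label{e:monotone}
\big(Y(q)-Y(p)\big)\cdot\big(\widetilde Y(q)-\widetilde Y(p)\big)>0\quad\text{for }p\ne q.
\end{equation}
In particular, $Y$ is an injective immersion of the interior of $R_s$.
\end{proposition}
\begin{proof}
By~\eqref{e:conj}, the derivative of $\widetilde Y$ along the positively oriented boundary is $i\partial_{\mathbf n}Y$. It vanishes on the arcs in $B_4\cup B_5$. By Proposition~\ref{p:boundary}(a), on the arcs in $B_1$, $B_3$, $B_2$ it is a positive multiple of $1$, $i$, $-e^{i\alpha}$ respectively. Thus $\widetilde Y$ runs once monotonically around the boundary of a triangle $\kappa T$. The Rad\'o--Kneser--Choquet theorem gives the claims about $\widetilde Y$ and shows that $J=|Y_z|^2-|Y_{\bar z}|^2>0$ in the interior.

For any tangent vector $v$ one has $dY(v)\cdot d\widetilde Y(v)=J|v|^2$. Given distinct interior points $p,q$, let $\sigma\colon[0,1]\to R_s$ be the preimage under $\widetilde Y$ of the affinely parametrized segment from $\widetilde Y(p)$ to $\widetilde Y(q)$. Then $d\widetilde Y(\dot\sigma)=\widetilde Y(q)-\widetilde Y(p)$, so the left hand side of~\eqref{e:monotone} equals $\int_0^1J|\dot\sigma|^2>0$.
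\end{proof}

\section{Maximal conformal structures}\label{s:max}

In this section we choose $s$ and $A$ so that $X_{s,A}$ is conformal. We begin with the function $\widehat E$, which by~\eqref{e:pyth} is an upper bound for all the energies $E(s,A)$. Note that stretching $R_s$ vertically onto $R_{s'}$ changes the energy of any map by a factor between $s/s'$ and $s'/s$. In particular, $\widehat E$ is continuous.

\begin{proposition}
\label{p:fourier}
There is a constant $e_\infty>0$ such that for all $s>0$
$$
e_\infty\tanh(\beta s)\leqslant e(s)<e_\infty.
$$
\end{proposition}
\begin{proof}
For $k\in\ZZ$ set $\mu_k=\beta+k\pi$ and $\phi_k(x)=e^{i\alpha+i\mu_kx}$. The functions $e^{ik\pi x}$, and hence the $\phi_k$, form an orthonormal basis of $L^2((0,1);\CC)$ regarded as a real Hilbert space. One has $\phi_k(0)\in e^{i\alpha}\RR$ and $\phi_k(1)\in i\RR$. If $f\in H^1(0,1)$ satisfies the same two conditions, then $f\bar\phi_k$ is real at both endpoints. Integration by parts gives $\langle-if',\phi_k\rangle=\mu_k\langle f,\phi_k\rangle$.

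A map $Y$ sends $B_2$ to $\ell_2$ and $B_3$ to $\ell_3$ exactly when $Y(\cdot,y)-c$ satisfies these conditions for almost all $y$. Writing $Y=c+\sum_kf_k(y)\phi_k(x)$ with $f_k$ real, we obtain
$$
D(Y)=\frac12\sum_k\int_0^s\big(f_k'^{\,2}+\mu_k^2f_k^2\big)\,dy.
$$
For a given value $f_k(0)=b_k$, the least value of the $k$-th integral is $|\mu_k|\tanh(|\mu_k|s)b_k^2$. Therefore,
\begin{equation}
\label{e:fourier}
e(s)=\min_{(b_k)\in\mB}\ \frac12\sum_k|\mu_k|\tanh(|\mu_k|s)\,b_k^2,
\end{equation}
where $\mB$ is the set of real sequences such that $\sum|\mu_k|b_k^2<\infty$ and $c+\sum b_k\phi_k$ is real-valued. This is a closed affine subspace of a weighted $\ell^2$ space. It does not depend on $s$, and $0\notin\mB$ since $c\notin\RR$. Hence $\frac12\sum|\mu_k|b_k^2$ attains a positive minimum $e_\infty$ on $\mB$. Both inequalities now follow from~\eqref{e:fourier} and $|\mu_k|\geqslant\beta$.
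\end{proof}

For the rest of the paper we fix the height $t>0$ so that $t^2<2(e_\infty-e(1))$. By~\eqref{e:hat} this means that $\widehat E(1)<e_\infty$. Since $e_\infty-e(s)$ decays exponentially and $t^2/2s$ does not, $\widehat E(s)>e_\infty$ for large $s$. At the same time, $\widehat E(s)\to e_\infty$ as $s\to\infty$. Thus we can fix $S>1$ such that
\begin{equation}
\label{e:gap}
\Lambda:=\max_{[1,S]}\widehat E>\Lambda_*:=\max\{e_\infty,\widehat E(S)\}.
\end{equation}
Let $\Lambda_n$ be the supremum of $E(s,A)$ over all $s\in[1,S]$ and all patterns $A$ with at most $n$ components. By~\eqref{e:pyth}, $\Lambda_n\leqslant\Lambda$.

\begin{proposition}
\label{p:max}
The supremum $\Lambda_n$ is attained at some pair $(s_n,A_n)$, and $\Lambda_n\to\Lambda$. For large $n$ one has $1<s_n<S$ and the pattern $A_n$ is proper. The number of components of $A_n$ tends to infinity.
\end{proposition}
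\begin{proof}
For $\mathbf a$ in the compact simplex $\{0\leqslant a_1\leqslant\ldots\leqslant a_{2n}\leqslant1\}$, let $A(\mathbf a)$ be the union of those intervals $[a_{2i-1},a_{2i}]$ which have positive length. To see that $\Lambda_n$ is attained, it suffices to show that $E(s,A(\mathbf a))$ is upper semicontinuous. Let $X=X_{s,A(\mathbf a)}$. Points have zero capacity, so there are Lipschitz functions $\chi_\delta\colon R_s\to[0,1]$, vanishing near $a_1,\ldots,a_{2n}$, such that $\chi_\delta\to1$ almost everywhere and $D(\chi_\delta)\to0$ as $\delta\to0$. Since $X$ is bounded, the maps
$$
Z_\delta=\chi_\delta X+(1-\chi_\delta)X_0
$$
converge to $X$ in $H^1$. For fixed $\delta$ one has $Z_\delta\in\mX(s,A(\mathbf a'))$ for all $\mathbf a'$ close to $\mathbf a$, because the two patterns differ only where $Z_\delta=X_0$. After vertical stretching, we conclude that the upper limit of $E(s',A(\mathbf a'))$ as $(s',\mathbf a')\to(s,\mathbf a)$ is at most $D(Z_\delta)$. Letting $\delta\to0$ gives the semicontinuity.

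Next, fix $s\in[1,S]$ with $\widehat E(s)=\Lambda$. Divide $[0,1]$ into $2n$ equal intervals and let $I_n$ be the union of every second one. The maps $X_{s,I_n}$ are bounded in $H^1$. Pass to a subsequence which realizes $\liminf E(s,I_n)$ and converges weakly to a map $Z$. The traces then converge strongly in $L^2$. On the bottom side one has
$$
\mathbf 1_{I_n}\,(d_1\circ X_{s,I_n})=0,\qquad(1-\mathbf 1_{I_n})\,(d_4\circ X_{s,I_n})=0,
$$
and $\mathbf 1_{I_n}\to\frac12$ weakly-$*$ in $L^\infty$. Hence $d_1\circ Z=d_4\circ Z=0$ there, that is, $Z\in\widehat\mX(s)$. It follows that
$$
\liminf\Lambda_n\geqslant\liminf E(s,I_n)\geqslant D(Z)\geqslant\Lambda.
$$

By~\eqref{e:gap}, $\Lambda_n>\Lambda_*$ for large $n$. On the other hand, for all $A$ and all $s\in[1,S]$,
\begin{gather*}
E(1,A)\leqslant\widehat E(1)<e_\infty,\qquad E(S,A)\leqslant\widehat E(S),\\
E(s,\varnothing)=\frac{t^2}{2s}<e_\infty,\qquad E(s,[0,1])=e(s)<e_\infty.
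\end{gather*}
Thus $1<s_n<S$ and $A_n$ is proper whenever $\Lambda_n>\Lambda_*$.

Finally, we claim that $\Lambda_k<\Lambda$ for every $k$. Otherwise $A_k$ is proper and~\eqref{e:pyth} gives $X_{s_k,A_k}=\widehat X_{s_k}$. This is impossible, since $ty/s_k$ does not satisfy the Neumann condition on $A_k$. As $\Lambda_n\to\Lambda$, only finitely many of the patterns $A_n$ have at most $k$ components.
\end{proof}

From now on $n$ is large enough for Proposition~\ref{p:max} to apply, and $X_n=(Y_n,h_n)$ denotes $X_{s_n,A_n}$.

\begin{proposition}
\label{p:conformal}
The map $X_n$ is conformal.
\end{proposition}
\begin{proof}
We omit the index $n$. The Hopf differential of $X$ is a multiple of $\Phi\,dz^2$, where
$$
\Phi=|X_x|^2-|X_y|^2-2iX_x\cdot X_y\in L^1(R_s).
$$
Let $\xi\colon R_s\to\CC$ be a smooth vector field such that $\Re\xi=0$ on the vertical sides, $\Im\xi=0$ on the bottom side, and $\Im\xi$ equals a constant $\eta$ on the top side. For small $\varepsilon$ the map $\psi_\varepsilon=\mathrm{id}+\varepsilon\xi$ is a diffeomorphism $R_s\to R_{s+\varepsilon\eta}$ which respects the sides. Therefore,
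$$
E(s+\varepsilon\eta,\psi_\varepsilon(A))=\min_{Z\in\mX(s,A)}D(Z\circ\psi_\varepsilon^{-1}).
$$
On the right, a coercive quadratic functional which depends smoothly on $\varepsilon$ is minimized over a fixed affine space. Hence the minimizer depends smoothly on $\varepsilon$, and the derivative of the minimum at $\varepsilon=0$ is
$$
\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}D(X\circ\psi_\varepsilon^{-1})=-\Re\int_{R_s}\Phi\,\xi_{\bar z}.
$$
The pattern $\psi_\varepsilon(A)$ has as many components as $A$, and $1<s<S$. By maximality,
\begin{equation}
\label{e:stationary}
\Re\int_{R_s}\Phi\,\xi_{\bar z}=0.
\end{equation}

Extend $\Phi$ to the torus $\CC/(2\ZZ+2is\ZZ)$ by $\Phi(\bar z)=\Phi(-\bar z)=\overline{\Phi(z)}$. For a smooth vector field $\xi$ on the torus, the quantity $\Re\int\Phi\,\xi_{\bar z}$ does not change when $\xi$ is averaged over the group generated by $z\mapsto\pm\bar z$. The averaged field is tangent to the sides of $R_s$, so this quantity vanishes by~\eqref{e:stationary}. By Weyl's lemma $\Phi$ is holomorphic on the whole torus. Thus it is a constant, which is real by symmetry. Taking $\xi=iy$ in~\eqref{e:stationary} shows that $\Phi=0$.
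\end{proof}

Passing to a subsequence, we assume that $s_n\to s_\infty$. We write $R=R_{s_\infty}$, $b=t/s_\infty$ and $\widehat X=\widehat X_{s_\infty}=(\widehat Y,by)$. To a map $Z$ of class $H^1$ we associate the varifold
$$
V_Z(f)=\int f\big(Z,\operatorname{span}\{Z_x,Z_y\}\big)\,|Z_x\wedge Z_y|\,dx\,dy,
$$
which does not change under reparametrization.

\begin{proposition}
\label{p:converge}
After vertical stretching of $R_{s_n}$ onto $R$, the maps $X_n$ converge to $\widehat X$ strongly in $H^1$. The map $\widehat X$ is conformal, and $V_{X_n}\to V_{\widehat X}$.
\end{proposition}
\begin{proof}
By~\eqref{e:pyth} and Proposition~\ref{p:max},
$$
D(\widehat X_{s_n}-X_n)=\widehat E(s_n)-\Lambda_n\leqslant\Lambda-\Lambda_n\to0.
$$
The stretched maps $\widehat X_{s_n}$ form a minimizing sequence in $\widehat\mX(s_\infty)$, so they converge to $\widehat X$ in $H^1$. With the Poincar\'e inequality this proves the first claim. The Hopf differentials then converge in $L^1$, and $\widehat X$ is conformal by Proposition~\ref{p:conformal}. Every subsequence has a further subsequence along which $X_n$ and $\nabla X_n$ converge almost everywhere and $|\nabla X_n|^2$ is dominated by an integrable function. The last claim follows by dominated convergence.
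\end{proof}

\section{Limits of embedded surfaces}\label{s:limits}

In this section we extend the disks $X_n$ by reflection. We treat two settings at the same time.
\begin{itemize}
\item[1)] {\em Local setting.} The integer $m\geqslant3$ is arbitrary, $\Gamma=\langle r_1,r_2,r_4\rangle$ is a group of order $4m$, and $U$ is the interior of $\bigcup_{g\in\Gamma}g\Pi$. Thus $U$ is the product of an open regular $m$-gon with $(-t,t)$, and $U\cap\Pi=\Pi\setminus(P_3\cup P_5)$.
\item[2)] {\em Periodic setting.} Here $m=3$, $\Gamma=\langle r_1,\ldots,r_5\rangle$ and $U=\RR^3$. The angles of $T$ are $\pi/3$, $\pi/2$, $\pi/6$, so $\Gamma$ is a crystallographic reflection group. Its translations form a lattice $\mL$ of index $24$, and we set $\TT=\RR^3/\mL$.
\end{itemize}
In both cases every orbit in $U$ meets $\Pi$ exactly once, and the stabilizer of a point of $U\cap\Pi$ is generated by the reflections $r_j$ which fix it. We refer to the fixed planes of the reflections in $\Gamma$ as {\em mirrors}.

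\subsection{Embeddedness}
Define
$$
M_n=U\cap\bigcup_{g\in\Gamma}gX_n(R_{s_n}).
$$

\begin{proposition}
\label{p:embedded}
The set $M_n$ is a smooth, orientable, properly embedded minimal surface in $U$, and $X_n$ is injective on $X_n^{-1}(U)$.
\end{proposition}
\begin{proof}
We omit the index $n$. The set $M$ is closed in $U$. Let $p\in X^{-1}(U)$ and $g\in\Gamma$. If $p$ is a boundary point, we extend $X$ near $p$ as in~\S\ref{s:prism}; only reflections from $\Gamma$ are involved. By Propositions~\ref{p:boundary}(b),~\ref{p:graph} and~\ref{p:conformal}, the map $gX$ is a conformal harmonic immersion near $p$. It parametrizes a small embedded minimal disk contained in $M$, which we call a {\em sheet}.

Since $X$ is locally injective on a compact set, a point of $M$ has finitely many representations $gX(p)$. Near this point $M$ is the union of the corresponding sheets. If the point lies on no mirror, then $p$ is an interior point, and by Proposition~\ref{p:graph} the representation is unique.

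Suppose that two sheets through some point have different germs there. Two distinct minimal disks with a common interior point cross transversally along some curve. This is clear if they are not tangent, and otherwise follows from the local description of their intersection, see~\cite[Theorem 7.3]{CM}. By the previous paragraph, such a curve lies in the union of the mirrors. After shortening it, we may assume that it lies in a single mirror $P$ and contains no image of a corner. By Proposition~\ref{p:boundary}(b), in every representation $gX(p)$ of a point of the curve, $p$ lies on an arc in some $B_j$, and $gP_j=P$. By~\eqref{e:normal}, the tangent planes of both sheets contain the normal vector of $P$. They also contain the tangent vector of the curve, so they coincide. This is a contradiction.

Thus all sheets through a point have the same germ, and $M$ is embedded. If $X(p)=X(q)\in U$ with $p\ne q$, then the two sheets agree, and nearby points of $M$ off the mirrors have two representations. Hence $X$ is injective on $X^{-1}(U)$. It follows that $M$ is obtained from copies of $X^{-1}(U)$, indexed by $g\in\Gamma$, by gluing the copies $g$ and $gr_j$ along $B_j$. Giving the copy $g$ the sign $\det g$ defines an orientation.
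\end{proof}

In particular, the varifold of $M_n$ is the restriction of $\sum_{g\in\Gamma}V_{gX_n}$ to $U$. By Proposition~\ref{p:converge},
\begin{equation}
\label{e:limit}
M_n\to\sum_{g\in\Gamma}V_{g\widehat X}\quad\text{as varifolds in }U.
\end{equation}
Since $X_n$ is conformal, each piece $gX_n(R_{s_n})$ has area $\Lambda_n\leqslant\Lambda$.

\subsection{The branch point}
The singularity of the limit comes from the corner $z=0$. The rectangle has a right angle there, while the triangle has the angle $\pi/m$.

\begin{proof}[Proof of Theorem~\ref{local:thm}]
We work in the local setting. Recall that $\widehat Y$ is the horizontal part of $X_{s_\infty,[0,1]}$, so that Propositions~\ref{p:boundary}(a) and~\ref{p:graph} apply to it. In the coordinate $\tau=z^{2/m}$ it extends to a harmonic map of a disk, which satisfies
$$
\widehat Y(\bar\tau)=\overline{\widehat Y(\tau)},\qquad\widehat Y(e^{2i\alpha}\tau)=e^{2i\alpha}\widehat Y(\tau),\qquad d\widehat Y(0)\ne0.
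$$
As $2\alpha\notin\pi\ZZ$, the differential at $0$ is complex linear, and by the first identity it is real. Since $\widehat Y(R)\subset T$, we obtain
\begin{equation}
\label{e:expansion}
\widehat Y(\tau)=a\tau+O(|\tau|^2),\qquad a>0.
\end{equation}
Let $\tau(w)$ be the local inverse, defined on a small disk $\DD_\rho$. It commutes with $r_1$ and $r_2$. By the injectivity of $\widehat Y$ in the interior of $R$, the only preimage in the interior of $R$ of an interior point $w$ of $T\cap\DD_\rho$ is $z=\tau(w)^{m/2}$. The height of $\widehat X$ at this point is $by=b\Im\tau(w)^{m/2}$. The function
$$
v(w)=b\,\big|\Im\tau(w)^{m/2}\big|
$$
is invariant under $r_1$ and $r_2$. Hence in $\DD_\rho\times(-t,t)$ the limit~\eqref{e:limit} is the sum of the graphs of $v$ and $-v$, which is~\eqref{e:graph}.

Since $m\geqslant3$, the gradient of $v$ tends to zero at the origin. Thus the tangent cone there is the plane $P_4$ with multiplicity two. If $m$ is even, then the maps $\tau\mapsto(\widehat Y(\tau),\pm b\Im\tau^{m/2})$ are harmonic on the $\tau$-disk. They are conformal on a sector, hence everywhere, and parametrize two distinct tangent minimal graphs. Let $m$ be odd. A smooth minimal surface through the origin and contained in the limit would be the graph of a real analytic function of modulus $v$. No such function exists, because along the ray $\arg w=\alpha$ the function $v$ vanishes to the non-integer order $m/2$. Therefore, the origin is a branch point.
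\end{proof}

\begin{proof}[Proof of Theorem~\ref{torus:thm}]
We work in the periodic setting. By Proposition~\ref{p:embedded}, $\Sigma_n=M_n/\mL$ is a closed embedded minimal surface in $\TT$, of area at most $24\Lambda$. It is connected, because each generator $r_j$ of $\Gamma$ fixes a point of $X_n(R_{s_n})$.

To parametrize the limit, take $24$ copies of $R$ indexed by $g\in\Gamma/\mL$. Glue the copy $g$ to the copies $gr_2$, $gr_3$, $gr_5$ and $gr_1r_4$ along its left, right, top and bottom side respectively. This gives a closed surface $\Sigma$. It is connected, since $r_4=(r_2r_1r_4)^3$ and so the four involutions generate $\Gamma$. Define $F\colon\Sigma\to\TT$ to be $g\widehat X$ on the copy $g$.

The map $\widehat X$ extends harmonically across the four sides by exactly these involutions. For the bottom side this holds because $\widehat Y$ extends by $r_1$, while $by$ is odd. Four copies meet at each vertex other than $z=0$, and $z$ extends to a conformal coordinate there. Thus, away from the vertices $z=0$, the map $F$ is conformal and harmonic. It is an immersion there, since the height $by$ has non-zero gradient. The element $r_2r_1r_4$ has order $6$, so twelve copies meet at a vertex $z=0$, and $\Sigma$ has two such vertices. At each of them $\zeta=z^{1/3}$ extends to a conformal coordinate. In the notation of~\eqref{e:expansion}, up to an isometry,
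$$
F(\zeta)=\big(\widehat Y(\zeta^2),\,b\Im\zeta^3\big)=\big(a\zeta^2+O(|\zeta|^4),\,b\Im\zeta^3\big).
$$
Hence $F$ is a branched minimal immersion, and $dF$ vanishes at exactly these two points. It is injective on the union of the interiors of the rectangles by Propositions~\ref{p:boundary}(a) and~\ref{p:graph}. The convergence of $\Sigma_n$ to $F(\Sigma)$ is~\eqref{e:limit}, and the proof of Theorem~\ref{local:thm} shows that the images of the two points are branch points.
\end{proof}

\begin{remark}
A corner with dihedral angle $\pi/k$ is shared by $2k$ pieces of $\Sigma_n$. If the pattern $A_n$ produces $N_n$ corners, it follows that $\chi(\Sigma_n)\leqslant24(1-N_n/4)$. By Proposition~\ref{p:max} the genus of $\Sigma_n$ tends to infinity, as the compactness theorems quoted in the introduction require.
\end{remark}

\subsection{The one-phase problem}
The surfaces $M_n$ are symmetric with respect to the plane $P_4$, so the transformation of Traizet~\cite{Tra14} can be applied to them. Since they are not complete, we verify the required properties directly.

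\begin{proof}[Proof of Theorem~\ref{bernoulli:thm}]
We work in the local setting and at first omit the index $n$. Let $G=\langle r_1,r_2\rangle$, $R'=R_s\setminus(B_3\cup B_5)$ and $W=\{0\leqslant\arg w\leqslant\alpha\}$. The surface $M$ meets $P_4$ orthogonally. Hence
$$
M^+=M\cap\{x_3\geqslant0\}=\bigcup_{g\in G}gX(R')
$$
is a surface with smooth boundary $M\cap P_4$. By~\eqref{e:conj}, the function
$$
f=\tfrac12(Y+\widetilde Y)\colon R_s\to W
$$
is holomorphic in the interior, with $f'=Y_z$. It maps $B_1$ to $\ell_1$ and $B_2$ to $\ell_2$, so it extends $G$-equivariantly to $M^+$. We regard $Y$ as the horizontal projection of $M$, and orient $M$ as in Proposition~\ref{p:embedded}. Then $df=\partial Y$ on $M^+$. By Proposition~\ref{p:graph} and continuity, $|\partial Y|\geqslant|\bar\partial Y|$ on $M^+$. The differential $dY$ never vanishes on a smooth surface, so $f$ is an immersion up to the boundary.

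We claim that $f$ is injective on $M^+$. Let $p,q\in R'$ and $f(p)=f(q)$. By continuity, the non-strict form of~\eqref{e:monotone} holds on all of $R_s$. It follows that $Y(p)=Y(q)$ and $\widetilde Y(p)=\widetilde Y(q)$. If $p\ne q$, then $p,q\in B_4$ by Proposition~\ref{p:graph}. Thus $X(p)=X(q)$, contrary to Proposition~\ref{p:embedded}. Furthermore, both $Y$ and $\widetilde Y$ take values in $W$. Hence $f(p)\in\ell_j$ implies $Y(p)\in\ell_j$ for $j=1,2$, so every element of $G$ which fixes $f(p)$ also fixes $X(p)$. Since each $G$-orbit meets $W$ exactly once, the claim follows.

Next, $\Re f\geqslant1/2$ on $B_3$ and $\Re f\geqslant\kappa/2$ on $B_5$. Integration by parts and~\eqref{e:normal} give
$$
2D(Y)=\int_{\partial R_s}Y\cdot\partial_{\mathbf n}Y=\int_{B_3}\lambda=\kappa\tan\alpha.
$$
As $D(Y_n)\to e(s_\infty)>0$, the numbers $\kappa$ are bounded away from zero. Hence there is $\rho>0$, independent of $n$, such that $f$ restricts to a proper embedding $f^{-1}(\DD_\rho)\to\DD_\rho$. Define $u$ on $\DD_\rho$ by
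$$
u\circ f=\tfrac12x_3\ \text{ on }f^{-1}(\DD_\rho),\qquad u=0\ \text{ outside }f(M^+).
$$
This function is continuous. Its positivity set is bounded in $\DD_\rho$ by the smooth curves $f(M\cap P_4)$, and it is harmonic on this set and smooth up to these curves. The conformality of $X$ reads $Y_z\overline{Y_{\bar z}}+h_z^2=0$, so that
$$
|\nabla u|^2\circ f=\frac{|h_z|^2}{|Y_z|^2}=\frac{|\bar\partial Y|}{|\partial Y|}\leqslant1.
$$
Equality holds on $M\cap P_4$, where the tangent plane is vertical. Thus $u=u_n$ is a $1$-Lipschitz classical solution with $0\leqslant u_n\leqslant t/2$.

It remains to find the limit. The maps $\widetilde Y_n$ send the bottom side to $\ell_1$ and the left side to $\ell_2$. By Proposition~\ref{p:converge} and the Poincar\'e inequality, after vertical stretching they converge in $H^1$ to the map associated with $\widehat Y$ by~\eqref{e:conj}. By harmonicity, $h_n\to by$ and $f_n\to\widehat f$ locally uniformly in the interior of $R$, where $\widehat f{}'=\widehat Y_z$ and $\widehat f(0)=0$. By~\eqref{e:expansion}, $\widehat f$ is a $G$-equivariant holomorphic function of $\tau$ with non-zero derivative at $\tau=0$. After decreasing $\rho$, let $\varphi$ be its inverse on $\DD_\rho$.

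Any uniform subsequential limit $u_\infty$ of the $u_n$ is $G$-invariant and satisfies $u_\infty(\widehat f(z))=by/2$ whenever $z$ is an interior point with $\widehat f(z)\in\DD_\rho$. Therefore, $u_\infty=\frac b2|\Im\varphi^{m/2}|$. By the Arzel\`a--Ascoli theorem the whole sequence converges uniformly to this function. Replacing $u_n(w)$ by $u_n(\rho w)/\rho$ and absorbing the constant factor into $\varphi$ completes the proof.
\end{proof}

\end{document}
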